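\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{thmabc}{Theorem}
\renewcommand{\thethmabc}{\Alph{thmabc}}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\mcL}{\mathcal{L}}
\newcommand{\mff}{\mathfrak{f}}
\newcommand{\mfF}{\mathfrak{F}}
\newcommand{\mfg}{\mathfrak{g}}
\newcommand{\mfh}{\mathfrak{h}}
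\newcommand{\mfk}{\mathfrak{k}}
\newcommand{\mfm}{\mathfrak{m}}
\newcommand{\mfn}{\mathfrak{n}}
\newcommand{\mfp}{\mathfrak{p}}
\newcommand{\mfz}{\mathfrak{z}}
\newcommand{\bfa}{\mathbf{a}}
\newcommand{\bfb}{\mathbf{b}}
\newcommand{\bfe}{\mathbf{e}}
\newcommand{\bfu}{\mathbf{u}}
\newcommand{\bfz}{\mathbf{z}}
\newcommand{\nl}{\triangleleft}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Quot}{Quot}
\DeclareMathOperator{\tr}{tr}

\title{Modular forms and zeta functions of free nilpotent groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11M41, 20E07, 20F18, 17B01, 11F80, 14G15}

\begin{document}

\begin{abstract}
We disprove the uniformity conjecture of Grunewald, Segal, and Smith in every nilpotency class $c\ge3$, both for subgroups and for normal subgroups. If a free nilpotent group of class $c$ has large rank, then no rational function in $p$ and $p^{-s}$ describes its local zeta functions on a set of primes of positive density. The obstruction comes from cusp forms of level one, which we detect by a congruence in the Grothendieck ring of varieties.
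\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the dependence on the prime $p$ of the number of subgroups of index $p^n$ in a free nilpotent group. We show that, from class three onwards, such numbers involve the Hecke eigenvalues of cusp forms. The proof rests on a localization formula that detects these terms without computing the numbers themselves.

\subsection{Uniformity of zeta functions of free nilpotent groups}

For a finitely generated group $G$, let $a^{\le}_m(G)$ and $a^{\nl}_m(G)$ be the numbers of subgroups and of normal subgroups of index $m$. For $G$ torsion-free nilpotent and $*\in\{\le,\nl\}$, Grunewald, Segal, and Smith \cite{GSS} defined
\[
 \zeta^*_G(s)=\sum_{m\ge1}a^*_m(G)m^{-s}=\prod_p\zeta^*_{G,p}(s),
 \qquad
 \zeta^*_{G,p}(s)=\sum_{n\ge0}a^*_{p^n}(G)p^{-ns},
\]
and proved that each local factor is rational in $p^{-s}$. One calls $\zeta^*_G$ \emph{uniform} if there is $W\in\Q(X,Y)$ with $\zeta^*_{G,p}(s)=W(p,p^{-s})$ for almost all $p$. It is \emph{finitely uniform} if finitely many such $W$ together account for all primes.

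Explicit computations often produce uniform answers. Shen and Voll \cite{ShV}, for instance, recently expressed the local subgroup zeta functions of each higher Heisenberg group by one rational function attached to a hyperoctahedral group. Du Sautoy \cite{duS01,duS02} showed that finite uniformity can fail, by writing an elliptic curve into the presentation of a group. No such arithmetic is visible in the free nilpotent group $F_{c,d}$ of class $c$ on $d$ generators. The \emph{uniformity conjecture} of \cite[p.~188]{GSS} (see also \cite{duS00,Voll11}) predicts that $\zeta^{\le}_{F_{c,d}}$ and $\zeta^{\nl}_{F_{c,d}}$ are uniform for all $c$ and $d$. It holds for $c\le2$ \cite{GSS,Voll05,SVV} and, by work of Woodward, for $(c,d)=(3,2)$; see \cite{duSW}.

Our main theorem refutes both halves of the conjecture in every class $c\ge3$.

\begin{thmabc}\label{thm:A}
Let $c\ge3$ and $*\in\{\le,\nl\}$. There is $d_0\in\N$ such that, for all $d\ge d_0$ and all $W\in\Q(X,Y)$, the set of primes $p$ with
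\[
 \zeta^*_{F_{c,d},p}(s)=W(p,p^{-s})
\]
has natural density zero. In particular, $\zeta^*_{F_{c,d}}$ is not finitely uniform.
\end{thmabc}

Together with the results in class at most two, this decides the question class by class.

\begin{cor}
Let $c\in\N$ and $*\in\{\le,\nl\}$. Then $\zeta^*_{F_{c,d}}$ is finitely uniform for infinitely many $d$ if and only if $c\le2$.
\end{cor}

The next theorem identifies an obstruction. For almost all $p$, the number $a^*_{p^n}(F_{c,d})$ counts the $\F_p$-points of a projective variety $\X^*_n(d)$; see Section~\ref{subsec:var}. It is therefore the trace of Frobenius on a unique virtual $\ell$-adic Galois representation $\chi(\X^*_n(d))$. By an \emph{eigenform} we mean a normalized cuspidal Hecke eigenform $\varphi$ for $\SL_2(\Z)$, and $\rho_\varphi$ denotes its Galois representation.

\begin{thmabc}\label{thm:B}
Let $c\ge3$ and $*\in\{\le,\nl\}$. For every sufficiently large prime $e$ and every eigenform $\varphi$ of weight $2e+2$ there is $n\in\N$ such that, for all sufficiently large $d$, some Tate twist of $\rho_\varphi$ has nonzero multiplicity in $\chi(\X^*_n(d))$.
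\end{thmabc}

For normal subgroups our bounds do not depend on the class, and they extend to free groups.

\begin{thmabc}\label{thm:C}
There is an absolute constant $d_0$ with the following property. Let $d\ge d_0$, and let $G$ be the free group of rank $d$ or one of the groups $F_{c,d}$ with $c\ge3$. Then, for any polynomials $P_n\in\Q[X]$, the set of primes $p$ with
\[
 a^{\nl}_{p^n}(G)=P_n(p)\qquad\text{for all }n\le5374
\]
has natural density zero.
\end{thmabc}

\begin{remark}
We have not tried to optimize the constants. The method needs many generators and says nothing about small $d$. For $*={\le}$, our bound $d_0$ depends on $c$.
\end{remark}

\subsection{Enumerating subalgebras modulo a prime}

It is not hard to find elliptic curves inside the varieties $\X^*_n(d)$. The difficulty is to show that their contributions do not cancel against those of the many strata that we cannot describe. To remove these strata, we choose an auxiliary prime $e$ and adjoin $m$ blocks of $e$ generators each. Let $\LL$ be the class of the affine line in the Grothendieck ring of varieties. In Proposition~\ref{prop:moment} we prove a refinement of the congruence
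\begin{equation}\label{eq:intro}
 \sum_n[\X^*_n(d+me)]\,T^n\equiv\sum_rT^r\int_{\X^*_r(d)}\Psi(T^e)^m
 \quad\bmod\bigl(e,\,(\LL-1)^{e-1},\,T^{e(e-1)}\bigr).
\end{equation}
The power series $\Psi$ enumerates the extensions of a given subalgebra, or ideal, to a single block. The zeta functions for large rank thus determine the moments of $\Psi$ on a variety of subalgebras in small rank.

We take $d=5$. The coefficient of degree three of $\Psi$ then involves the $e$th powers of linear sections of the Grassmannian $\Gr(2,5)$, which are generically elliptic normal quintics. A suitable combination of moments isolates the average of $|\mathcal E(\F_p)|^{2e}$ over all elliptic curves $\mathcal E$. This average contains the trace of the Hecke operator $T_p$ in weight $2e+2$.

\subsection{Related work: non-uniform counting problems}

The closest earlier result is due to du Sautoy and Lee \cite{duSL}. They announce a computation of $a^{\nl}_{p^{13}}(F_{8,2})$, which involves the number of roots modulo $p$ of a cubic with Galois group $S_3$. Hence $\zeta^{\nl}_{F_{8,2}}$ is not uniform, even on residue classes, and this is the first counterexample to the conjecture for normal subgroups. Their coefficient is given by one of three polynomials in $p$, so it leaves finite uniformity open, and their work does not address subgroups. To our knowledge, Theorem~\ref{thm:A} gives the first counterexamples to the conjecture for subgroups, and the first failure of finite uniformity for either kind of zeta function of a free nilpotent group. For a recent connection between modular forms and the subrings of $\Z^n$, see \cite{Sub}.

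Several ideas used below are borrowed. The congruence \eqref{eq:intro} combines torus localization, as in \cite{Bia}, with the orbit counting behind Lucas' theorem and its $q$-analogue. The plan of extracting ever finer counts from a family assumed to be polynomial is that of Belkale and Brosnan \cite{BB} in their work on Kontsevich's conjecture. The moments of point counts of elliptic curves were determined by Birch \cite{Birch}, and we use Fisher's invariant theory of genus one quintics \cite{Fisher}.

\subsection{Organization}

Section~\ref{sec:galois} defines the varieties $\X^*_n(d)$ and the functionals with which we test them. Section~\ref{sec:quintics} evaluates these functionals on families of linear sections of $\Gr(2,5)$. The localization formula is the subject of Section~\ref{sec:loc}. We apply it to ideals in Section~\ref{sec:ideals} and to subalgebras in Section~\ref{sec:subalgebras}. Theorems~\ref{thm:A}, \ref{thm:B}, and~\ref{thm:C} are deduced in Section~\ref{sec:proofs}.

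\subsection{Further notation}

We put $[n]=\{1,\dots,n\}$ and fix $c\ge3$. A \emph{variety} is a reduced separated scheme of finite type over $\Q$, possibly reducible. Constructible sets are treated as varieties by cutting them into locally closed pieces. We describe varieties by their points over an arbitrary field $k$ of characteristic zero.

Set $R=k[[t]]$ and $M_R=M\otimes_kR$. An element $h\in M_R$ is written $h=h_0+th_1+\cdots$. For a submodule $H\subseteq M_R$, we denote by $\overline H$ its image in $M=M_R/tM_R$, and we call $\dim_kM_R/H$ its \emph{colength}. The free nilpotent Lie algebra of class $c$ on a vector space $V$ is $\mff(V)$. We write $\mfg=\mff(V)$ and $\gamma_i=\gamma_i(\mfg)$ for the terms of its lower central series. Subspaces of free nilpotent Lie algebras carry the filtration induced by this series, with graded pieces $\gr_i$.

\medskip
\begin{center}
\begin{tabular}{l|l|l}
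Symbol & Meaning & Defined in\\ \hline\hline
$\X^*_n(d)$, $\X^*_{n,\bfa}(d)$ & subalgebras or ideals of colength $n$ and type $\bfa$ & Section~\ref{subsec:var}\\
$\mu$ & $\varphi$-functional & Definition~\ref{def:functional}\\
$C_K$ & linear section of $\Gr(2,5)$ & Section~\ref{sec:quintics}\\
$\K(B)$, $\Lambda$, $\bar\mu$ & reductions modulo $(e,(\LL-1)^{e-1})$ & Section~\ref{subsec:K}\\
$A$, $\Psi$ & truncated tensor algebra, series of extensions & Section~\ref{subsec:ext}
\end{tabular}
\end{center}

\section{Varieties of subalgebras and their Galois representations}\label{sec:galois}

Here we translate the counting problem into geometry. We also show that a Galois representation that occurs for one number of generators occurs for all large numbers of generators.

\subsection{Varieties of subalgebras and ideals}\label{subsec:var}

Let $\dim V=d$. We write $\X^{\le}_n(d)$ and $\X^{\nl}_n(d)$ for the varieties of $R$-subalgebras and of $R$-ideals of colength $n$ in $\mfg_R$. They are closed in a Grassmannian of subspaces of $\mfg_R/t^n\mfg_R$. The \emph{type} of a subalgebra $H$ is the vector $\bfa(H)=(a_1,\dots,a_{c-1})$, where
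\[
 a_i=\dim\gr_i\mfg-\dim\gr_i\overline H .
\]
The points of type $\bfa$ form a locally closed $\GL(V)$-stable subset $\X^*_{n,\bfa}(d)$.

For fixed $c,d,n$ and almost all primes $p$ we have
\begin{equation}\label{eq:transfer}
 a^*_{p^n}(F_{c,d})=|\X^*_n(d)(\F_p)|.
\end{equation}
Indeed, by \cite[Thm.~4.1]{GSS} the left-hand side counts subalgebras, or ideals, of the free nilpotent Lie algebra over $\Z_p$. The right-hand side counts the same objects over $\F_p[[t]]$. Both counts are given by one cone integral \cite[\S5]{duSG}, so they agree for large $p$ by the transfer principle \cite[\S9]{CL}.

\begin{lemma}\label{lem:poly}
Fix $c$, $n$, and $p$. The number of subalgebras, or ideals, of colength $n$ in the free nilpotent $\F_p[[t]]$-Lie algebra $L$ of class $c$ and rank $d$ is a polynomial in $p^d$ of degree at most $n'=n(n+1)^{c-1}$, with coefficients independent of $d$.
\end{lemma}

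\begin{proof}
Let $H_0=H$ be a subalgebra of colength $n$, and set $H_{i+1}=\{x\in H_i\mid[x,L]\subseteq H_i\}$. By induction and the Jacobi identity, $[H,H_i]\subseteq H_i$. Hence $H_i/H_{i+1}$ embeds into $\Hom_{\F_p}(L/H,L/H_i)$. It follows that $H_{c-1}$, which is an ideal, has colength at most $n'$.

The number in question is therefore $\sum|\mathrm{Epi}(L,Q)|/|\mathrm{Aut}(Q,Q')|$. The sum runs over the isomorphism classes of pairs in which $Q$ has class at most $c$ and dimension at most $n'$, and $Q'$ is a subalgebra, or ideal, of colength $n$ containing no nonzero ideal. If $Q$ has dimension $i$ and minimal number of generators $j$, then $|\mathrm{Epi}(L,Q)|=p^{d(i-j)}\prod_{l=0}^{j-1}(p^d-p^l)$.
\end{proof}

\subsection{Functionals attached to eigenforms}

Fix a prime $\ell$ and an embedding $\overline\Q\subset\overline\Q_\ell$. Let $\mathcal R$ be the Grothendieck group of continuous finite-dimensional $\overline\Q_\ell$-representations of $G_\Q=\mathrm{Gal}(\overline\Q/\Q)$ that are unramified almost everywhere. A variety $Y$ has the class $\chi(Y)=\sum_i(-1)^i[H^i_c(Y_{\overline\Q},\overline\Q_\ell)]\in\mathcal R$. Geometric Frobenius at almost every $p$ has trace $|Y(\F_p)|$ on $\chi(Y)$. By Chebotarev's theorem these traces determine $\chi(Y)$.

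We use the following facts. Hodge--Tate weights are normalized so that $\overline\Q_\ell(-1)$ has weight~$1$.
\begin{enumerate}
\item[(G1)] An eigenform $\varphi$ has a two-dimensional representation $\rho_\varphi$ whose Frobenius traces are its Hecke eigenvalues \cite{Deligne}. As $\varphi$ has level one, $\rho_\varphi$ is irreducible on every open subgroup of $G_\Q$ \cite[\S4]{Ribet}.
\item[(G2)] If $\varphi$ has weight $w$, then $\rho_\varphi$ has Hodge--Tate weights $0$ and $w-1$ \cite{Fal87}. The irreducible constituents of $H^*_c(Y_{\overline\Q},\overline\Q_\ell)$ have Hodge--Tate weights between $0$ and $\dim Y$. This is \cite{Fal88} for smooth projective $Y$, and the general case follows by resolution of singularities and induction on the dimension.
\item[(G3)] Distinct eigenforms are not twists of one another, because twisting by a primitive Dirichlet character of conductor $f$ gives a newform of level $f^2$ \cite{AL}.
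\end{enumerate}

An irreducible representation is \emph{related to $\varphi$} if it has the form $\rho_\varphi(-j)\otimes\tau$, where $j\in\Z$ and $\tau$ has finite image. By (G1) and (G2), it then determines $j$ and $\tau$. Let $\overline\Z$ be the ring of algebraic integers, and regard $\LL$ as an indeterminate.

\begin{definition}\label{def:functional}
A \emph{$\varphi$-functional} is an additive map $\mu\colon\mathcal R\to\overline\Z[\LL^{\pm1}]$ such that $\mu(\rho_\varphi)=1$, $\mu(M(-1))=\LL\,\mu(M)$ for all $M$, and $\mu(M)=0$ for all irreducible $M$ not related to $\varphi$. We abbreviate $\mu(\chi(Y))$ to $\mu(Y)$.
\end{definition}

A $\varphi$-functional vanishes on the trivial representation and, by (G2) and (G3), on $\rho_{\varphi'}$ for every eigenform $\varphi'\ne\varphi$.

\begin{prop}\label{prop:large-d}
Let $\mu$ be a $\varphi$-functional and fix $n$. There is $P\in\overline\Q(\LL)[X]$ such that $\mu(\X^*_n(d))=P(\LL^d)$ for all $d$, and $P$ is determined by the values for $d\le n'$. In particular, if $\mu(\X^*_n(d))\ne0$ for one $d$, then this holds for all sufficiently large $d$.
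\end{prop}

\begin{proof}
By Lemma~\ref{lem:poly} the point counts satisfy, as functions of $d$, the linear recurrence with characteristic polynomial $\prod_{i=0}^{n'}(X-p^i)$. Since point counts determine classes in $\mathcal R$, the values $\mu(\X^*_n(d))$ satisfy the recurrence with characteristic polynomial $\prod_{i=0}^{n'}(X-\LL^i)$.
\end{proof}

\section{Linear sections of a Grassmannian}\label{sec:quintics}

Throughout this section $\dim V=5$. For a subspace $K\subseteq\wedge^2V^*$, let
\[
 C_K=\Gr(2,V^*)\cap\PP(K)=\{\Pi\subseteq V^*\mid\dim\Pi=2,\ \wedge^2\Pi\subseteq K\}.
\]
We first describe these sections for $\dim K\le5$, and then evaluate $\varphi$-functionals on their fibre powers.

\begin{lemma}\label{lem:sections}
Let $k$ be algebraically closed and $\dim K\le5$. Then one of the following holds.
\begin{enumerate}
\item[(a)] $\dim K=5$ and $C_K$ is a smooth curve of genus one.
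\item[(b)] $C_K$ has a finite filtration by closed subsets whose successive differences have the form $\Aff^i$ or $\Aff^i\times(\Aff^1\setminus\text{finite set})$.
\end{enumerate}
\end{lemma}

\begin{proof}
The intersection is transverse at $\Pi$ if and only if the map $\pi\colon K\to\wedge^2(V^*/\Pi)$ is onto. If it is transverse everywhere, then $C_K$ is finite for $\dim K\le4$. For $\dim K=5$ it is a smooth connected curve, with trivial canonical bundle by adjunction.

Otherwise, fix $\Pi\in C_K$ at which $\pi$ has rank at most two, and sort the points $\Pi'\ne\Pi$ of $C_K$ by $\dim(\Pi\cap\Pi')$. Those with $\Pi\cap\Pi'$ a line map to $\PP(\Pi)=\PP^1$. The fibre over $k\xi$ is the projective space $\{[\eta]\in\PP(V^*/k\xi)\mid\xi\wedge\eta\in K\}$ with one point removed.

Those with $\Pi\cap\Pi'=0$ map to $\PP(\pi(K))$, which has dimension at most one. Let $\xi,\eta\in V^*$ lift a basis of the image of $\Pi'$ in $V^*/\Pi$. The planes with this image are $\langle\xi+u,\eta+v\rangle$ with $u,v\in\Pi$. Since $u\wedge v\in K$, such a plane lies in $C_K$ if and only if $\xi\wedge\eta+\xi\wedge v+u\wedge\eta\in K$. This condition is affine-linear in $(u,v)$. Both families are trivial away from finitely many points of the base, which gives (b).
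\end{proof}

\begin{definition}
Let $B$ be a variety. A constructible family $(K_b)_{b\in B}$ of subspaces of $\wedge^2V^*$ of dimension at most $5$ is \emph{full} if all fibres of the map $\{b\mid\dim K_b=5\}\to\Gr(5,\wedge^2V^*)$ are affine spaces of one dimension $l$. We write $C\to B$ for the family of the $C_{K_b}$, and $C^i$ for its $i$th fibre power over $B$.
\end{definition}

\begin{prop}\label{prop:birch}
Consider a full family over $B$. Let $e>\dim B$, let $\varphi$ be an eigenform of weight $2e+2$, and let $\mu$ be a $\varphi$-functional. Then $\mu(C^i|_{B'})=0$ for $0\le i\le e$ and all locally closed $B'\subseteq B$, whereas
\[
 \mu(C^{2e})=-\LL^{l+10}\prod_{j=2}^5(\LL^j-1).
\]
\end{prop}

\begin{proof}
Split $B$ according to the two cases of Lemma~\ref{lem:sections}. By Noetherian induction, every locally closed part of the locus (b) can be cut into pieces $B'$, each with a finite \'etale cover $\tilde B$ over which $C$ is filtered by products of affine spaces and of affine lines with disjoint sections removed. By excision, every constituent of $H^*_c(C^i\times_B\tilde B)$ is a Tate twist of a constituent of $H^*_c(\tilde B)$. The same then holds for the direct summand $H^*_c(C^i|_{B'})$. By (G2), the Hodge--Tate weights of such a constituent differ by at most $\dim B<2e+1$. So the locus (b) contributes nothing, whatever the value of $i$. Over the locus (a) and for $i\le e$ we have $\dim C^i<2e+1$, and (G2) gives the first claim.

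It remains to compute $\sum_K|C_K(\F_p)|^{2e}$ for large $p$, where $K$ runs over the $\F_p$-rational subspaces in case (a). The ordered bases of these subspaces are the nonsingular genus one models of degree five. By \cite[Thm.~4.4, Props.~4.6, 4.7, 4.13]{Fisher}, such a model has invariants $c_4,c_6$ with $c_4^3\ne c_6^2$, and its curve has Jacobian $\mathcal E\colon y^2=x^3-27c_4x-54c_6$. Moreover, for each such pair $(c_4,c_6)$, the models with these invariants form one geometric orbit of $\SL_5\times\SL_5$, with finite stabilizers. By Lang's theorem this orbit has $|\SL_5(\F_p)|^2$ rational points, and $|C_K(\F_p)|=|\mathcal E(\F_p)|$. Dividing by $|\GL_5(\F_p)|$, we find
\[
 \sum_K|C_K(\F_p)|^{2e}=\frac{|\SL_5(\F_p)|}{p-1}\sum_{c_4^3\ne c_6^2}|\mathcal E(\F_p)|^{2e}.
\]

Let $s_j(\mathcal E)$ be the trace of Frobenius on $\mathrm{Sym}^jH^1(\mathcal E)$. Then $|\mathcal E(\F_p)|^{2e}=(p+1-s_1)^{2e}$ is the sum of $s_{2e}$ and a linear combination of $s_0,\dots,s_{2e-1}$ whose coefficients are integer polynomials in $p$. By the Eichler--Selberg trace formula in the form of \cite{Birch,Deligne},
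\[
 \frac1{p-1}\sum_{c_4^3\ne c_6^2}s_j(\mathcal E)=
 \begin{cases}
 p,&j=0,\\
 0,&j\text{ odd},\\
 -1-\tr\bigl(T_p\mid S_{j+2}(\SL_2(\Z))\bigr),&j>0\text{ even}.
 \end{cases}
\]
The form $\varphi$ occurs only for $j=2e$, and there with coefficient $-1$. The claim follows, since $|\SL_5(\F_p)|=p^{10}\prod_{j=2}^5(p^j-1)$ and each $K$ arises from $p^l$ points of $B$.
\end{proof}

\section{Localization modulo a prime}\label{sec:loc}

Let $e$ be an odd prime. After setting up the relevant Grothendieck rings in Section~\ref{subsec:K}, we define the series $\Psi$ in Section~\ref{subsec:ext} and prove the moment formula in Section~\ref{subsec:moment}. Section~\ref{subsec:isolate} explains how moments single out a stratum.

\subsection{Grothendieck rings}\label{subsec:K}

For a variety $B$, let $K_0(\mathrm{Var}/B)$ be the Grothendieck ring of varieties over $B$, with multiplication given by the fibre product. By spreading out, an identity in this ring may be checked over the residue fields of the points of $B$. We use this to compute classes fibre by fibre. Put
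\[
 \mathfrak a_e=\bigl(e,(\LL-1)^{e-1}\bigr),\qquad\Lambda=\Z[\LL]/\mathfrak a_e,\qquad\K(B)=K_0(\mathrm{Var}/B)/\mathfrak a_e,
\]
and $\K=\K(\operatorname{Spec}\Q)$. Forgetting the map to $B$ defines a $\Lambda$-linear map $\int_B\colon\K(B)\to\K$. An element of $\K(B)$ is \emph{elementary} if $B$ has a finite partition into locally closed sets on each of which it is a polynomial in $\LL$.

The map $x\mapsto x^e$ is a ring endomorphism of $\K(B)$ that annihilates $\LL-1$. In particular,
\begin{equation}\label{eq:frob}
 P(\LL)^e=P(1)\qquad\text{for all }P\in\Z[X].
\end{equation}
A $\varphi$-functional $\mu$ induces a $\Lambda$-linear map $\bar\mu\colon\K\to\overline\Z[\LL^{\pm1}]/\mathfrak a_e=(\overline\Z/e\overline\Z)\otimes_{\F_e}\Lambda$. We apply it to polynomials coefficientwise.

\begin{cor}\label{cor:nonzero}
In the situation of Proposition~\ref{prop:birch}, let $e$ be prime and let $\theta\in\K(B)$ be elementary. Then $\bar\mu\bigl(\int_B(\theta+2[C]^e)^2\bigr)\ne0$.
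\end{cor}

\begin{proof}
The value is $-4\LL^{l+10}\prod_{j=2}^5(\LL^j-1)$. As $e>\dim B\ge25$, this is a unit multiple of $(\LL-1)^4$, which is nonzero in $\Lambda$.
\end{proof}

Let $E$ be a vector space with basis $y_i$, $i\in\Z/e$. Let $D$ be the diagonal torus of $\GL(E)^m$, and let $S=D\cap\SL(E)^m$. The group $\Gamma=(\Z/e)^m$ acts on $E^{\oplus m}$ by shifting the bases of the $m$ summands, and it normalizes $S$.

\begin{lemma}\label{lem:loc}
Let $M$ be a representation of $S\rtimes\Gamma$, and let $Y\subseteq\PP(M)$ be a stable locally closed subset. Then $[Y]=[Y^S]$ in $\K$.
\end{lemma}

\begin{proof}
Partition $Y$ into sets $Y_\Omega$ according to the set $\Omega$ of $S$-weights in which a point has a nonzero component. The sets with $|\Omega|=1$ make up $Y^S$. The group $\Gamma$ permutes the $Y_\Omega$, so those with $\Omega$ not $\Gamma$-stable contribute a multiple of $e$.

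Suppose that $\Omega$ is $\Gamma$-stable and $|\Omega|>1$. The differences of its elements generate a nonzero $\Gamma$-stable lattice $\Xi\subseteq X^*(S)$. Since $X^*(S)\otimes\Q\cong\Q(\zeta_e)^m$ is a sum of irreducible $\Q\Gamma$-modules of dimension $e-1$, the rank of $\Xi$ is at least $e-1$. Now $S$ acts on $Y_\Omega$ through the split torus $S'$ with character group $\Xi$. Choose a basis of each weight space, and partition $Y_\Omega$ according to the first nonzero coordinate in each weight. On each part, Laurent monomials of degree zero in these coordinates define an equivariant map to $S'$. The part is therefore the product of $S'$ and a fibre, and its class is divisible by $(\LL-1)^{e-1}$.
\end{proof}

\subsection{Extensions}\label{subsec:ext}

Fix $*$ and $V$, with $\dim V=d$. If $*={\le}$, we assume that $e>c$. The algebra $\mfF=\mff(V\oplus E)$ is graded by the multidegree $\alpha\in\N_0^{\Z/e}$ in the $y_i$. We write $|\alpha|$ for the sum of the entries of $\alpha$, and $\bfe_i$ for the multidegree of $y_i$. Then $\mfF_0=\mfg$, and $\mfn=\bigoplus_{\alpha\ne0}\mfF_\alpha$ is an ideal.

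Let $A$ be the tensor algebra of $V$ modulo the tensors of degree at least $c$. There is a natural Lie homomorphism $\mfg\to A$, and it annihilates $\gamma_c$. Lazard elimination \cite{Reu} shows the following. The space $\mfF_{\bfe_i}=Ay_i$ is a free $A$-module of rank one under the adjoint action, and these spaces generate $\mfn$. The bracket identifies $\mfF_{\bfe_i+\bfe_{i'}}$ with the quotient of $A\otimes A$ (if $i\ne i'$) or of $\wedge^2A$ (if $i=i'$) by the elements of degree at least $c-1$.

The \emph{profile} of a multigraded submodule $\bigoplus N_\alpha$ records the colength of each $N_\alpha$ in $(\mfF_\alpha)_R$, together with the codimension of $\gr_i\overline N_\alpha$ in $\gr_i\mfF_\alpha$ for each $i\in[c]$.

\begin{definition}\label{def:ext}
An \emph{extension} of $H\in\X^*_r(d)$ is a multigraded submodule $N\subseteq\mfn_R$ of finite colength such that
\begin{enumerate}
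\item $H\oplus N$ is a subalgebra (if $*={\le}$) or an ideal (if $*={\nl}$) of $\mfF_R$,
\item $N_\alpha=(\mfF_\alpha)_R$ whenever $|\alpha|\ge e$,
\item the profile of $N$ is invariant under the cyclic shift of multidegrees.
\end{enumerate}
\end{definition}

The shift acts freely on the multidegrees with $0<|\alpha|<e$. Hence an extension has colength $ej$ for an integer $j$, its \emph{size}, and $H\oplus N$ has type $\bfa(H)+e\bfb$ for some $\bfb\in\N_0^{c-1}$. Let $Y_{j,\bfb}\to\X^*_r(d)$ be the variety of extensions with these invariants. With $\bfz=(z_1,\dots,z_{c-1})$ we define, over each $\X^*_r(d)$,
\[
 \Psi(U,\bfz)=\sum_{j,\bfb}[Y_{j,\bfb}]\,U^j\bfz^{\bfb}\in\K(\X^*_r(d))[\bfz][[U]].
\]

We write $N_{\bfe_i}=J_iy_i$ with $J_i\subseteq A_R$, and $j_1$ for the common colength of the $J_i$. If $j_1=0$, then $N=\mfn_R$.

\subsection{The moment formula}\label{subsec:moment}

\begin{prop}\label{prop:moment}
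For all $m\ge0$ we have, in $\K[\bfz][T]/(T^{e(e-1)})$,
\[
 \sum_{n,\bfa}[\X^*_{n,\bfa}(d+me)]\,T^n\bfz^{\bfa}
 =\sum_{r,\bfa}T^r\bfz^{\bfa}\int_{\X^*_{r,\bfa}(d)}\Psi(T^e,z_1^e,\dots,z_{c-1}^e)^m .
\]
\end{prop}

\begin{proof}
Let $n<e(e-1)$, and take $V\oplus E^{\oplus m}$ as the space of generators. By Lemma~\ref{lem:loc}, applied to the Pl\"ucker embedding, we may replace $\X^*_{n,\bfa}(d+me)$ by the set of its $S$-stable points $H'$. Let $\mfn^{(i)}$ be the ideal of $\mff(V\oplus E^{\oplus m})_R$ spanned by the elements of degree at least $i$ in $E^{\oplus m}$. Two distinct $D$-weights of total degree less than $e$ have distinct restrictions to $S$.

We claim that only the $H'$ containing $\mfn^{(e)}$ contribute. For subalgebras, $\mfn^{(e)}=0$. For ideals, let $Q^{(i)}$ be the image of $\mfn^{(i)}$ modulo $H'$, and suppose that $Q^{(e)}\ne0$. Since $\mfn^{(i+1)}=[\mfn^{(1)},\mfn^{(i)}]$, the $S$-modules $Q^{(i)}/Q^{(i+1)}$ with $i\in[e-1]$ are all nonzero. If their characters were all $\Gamma$-invariant, then their dimensions would be multiples of $e$, giving $n\ge e(e-1)$. Sorting by these characters thus partitions the locus $Q^{(e)}\ne0$ into pieces that $\Gamma$ permutes without fixing any. Its class is divisible by $e$, as claimed.

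The remaining $H'$ are $D$-stable. Sort them by their profiles with respect to the $D$-weights. As before, only $\Gamma$-invariant profiles contribute. A weight of total degree less than $e$ that involves two of the $m$ summands has a $\Gamma$-orbit with at least $e^2>n$ elements. So $H'$ contains the weight spaces of all such weights, and it contains $\mfn^{(e)}$. Hence it contains the ideal spanned by all weight spaces involving two or more summands. To give such an $H'$ is the same as to give its component $H$ of weight zero and $m$ independent extensions of $H$. Colengths and types add up as stated.
\end{proof}

\subsection{Isolating a stratum}\label{subsec:isolate}

\begin{lemma}\label{lem:isolate}
Let $B_0,B_1,\dots$ be varieties, and suppose given, over each $B_i$, a series
\[
 \Phi(U)=\Theta+\kappa U^2+\beta U^3+O(U^4)\in\K(B_i)[z][[U]].
\]
Assume that $\Theta\in\Lambda[z,U]$ is independent of $i$, and that $\kappa$ is a constructible function with values in a fixed set $\mathcal S\subseteq\F_e[z]$ of $s$ elements. Let $r<e$. Assume that, for all $m\ge0$ and $n\le r+6se$, the map $\bar\mu$ annihilates the coefficient of $T^n$ in $\sum_iT^i\int_{B_i}\Phi(T^e)^m$. Then
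\[
 \bar\mu\Bigl(\int_{B_r\cap\{\kappa=\kappa_0\}}\beta^2\Bigr)=0\qquad\text{for all }\kappa_0\in\mathcal S .
\]
\end{lemma}

\begin{proof}
The series
\[
 \Delta(U)=(\Phi-\Theta-\kappa_0U^2)^2\prod_{\kappa'\in\mathcal S\setminus\{\kappa_0\}}(\Phi-\Theta-\kappa'U^2)^3
\]
is a polynomial in $\Phi$ over $\Lambda[z,U]$. So $\bar\mu$ annihilates the coefficient of $T^{r+6se}$ in $\sum_iT^i\int_{B_i}\Delta(T^e)$. Where $\kappa\ne\kappa_0$, the order of $\Delta$ in $U$ is at least $4+9+6(s-2)=6s+1$. Where $\kappa=\kappa_0$, we have
\[
 \Delta=U^{6s}\beta^2\prod_{\kappa'\ne\kappa_0}(\kappa_0-\kappa')^3+O(U^{6s+1}).
\]
Hence only indices $i\le r$ with $i\equiv r\bmod e$ contribute to that coefficient, and $r<e$ forces $i=r$. The product over $\kappa'$ is a nonzero element of $\F_e[z]$. It may be cancelled, because $\bar\mu$ takes values in an $\F_e$-vector space.
\end{proof}

\section{Counting ideals}\label{sec:ideals}

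We now take $*={\nl}$ and $\dim V=5$, and set all $z_i$ equal to $1$. We compute $\Psi$ up to degree three and deduce the following result.

\begin{theorem}\label{thm:ideals}
Let $e\ge149$ be a prime, $\varphi$ an eigenform of weight $2e+2$, and $\mu$ a $\varphi$-functional. Then $\mu(\X^{\nl}_n(d))\ne0$ for some $d$ and some $n\le10+36e$.
\end{theorem}

\subsection{Extensions of size at most three}

Let $\mfm$ be the maximal ideal of $A_R$, and let $P=V\oplus kt\cong\mfm/\mfm^2$. Because $c\ge3$, the space $\mfm^2/\mfm^3$ is the quotient of $P\otimes P$ by the tensors $t\otimes x-x\otimes t$. For an ideal $I$ of $\mfg_R$, put
\[
 \kappa(I)=\dim\mfm/(\mfm^2+IA_R)\in[6].
\]
Thus $\kappa(I)=6$ if and only if $\overline I\subseteq\gamma_2$. In that case, let $K_I\subseteq\wedge^2V^*$ be the annihilator of $\gr_2\overline I$, and let $C$ be the family of the sections $C_{K_I}$.

\begin{prop}\label{prop:psi-ideals}
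We have $\Psi=\Theta+\kappa U^2+\beta U^3+O(U^4)$, with $\Theta\in\Lambda[U]$ independent of $I$. On the locus $\kappa=6$, the class $\beta-2[C]^e$ is elementary.
\end{prop}

\begin{proof}
Each $J_i$ is a left ideal of $A_R$ containing $IA_R$. Let $\Quot_j$ be the family of such left ideals of colength $j$. The extensions with $j_1=j$ are arbitrary $e$-tuples of points of $\Quot_j$ with a common profile. Since $x\mapsto x^e$ is additive, their class is $[\Quot_j]^e$. We go through the pairs $1\le j_1\le j\le3$.

\emph{Case $j_1=1$.} Here $J_i=\mfm$. The ideal generated by the $\mfm y_i$ is the kernel of the map $\mfn_R\to\mff(E)$ that sends $t$ and $V$ to zero, and it contains $[\mfg_R,\mfn_R]$. So these extensions correspond to multigraded ideals of $\mff(E)$, independently of $I$. For $j\le3$ the quotient has class at most three. The components of degree two are determined by the profile, since their ambient spaces have dimension at most one. Those of degree three then range independently over Grassmannians. These extensions and the trivial one make up $\Theta$.

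\emph{Case $j_1=j=2$.} The fibre of $\Quot_2$ is $\PP^{\kappa-1}$, so $[\Quot_2]^e=\kappa$ by \eqref{eq:frob}. This proves the first assertion. From now on let $\kappa=6$.

\emph{Case $j_1=2$, $j=3$.} The module $A_R/J_i$ is described by a point $[\xi_i]\in\PP(P^*)$. It has a basis $v_i,w_i$ with $xv_i=\xi_i(x)w_i$ and $xw_i=0$ for $x\in P$. One further orbit of multidegrees $\alpha$ has colength one, and $|\alpha|=2$ because $N$ is an ideal. For $\alpha=\bfe_i+\bfe_{i'}$, the component $N_\alpha$ is given, up to scaling, by a nonzero bilinear form $\omega$ on $A_R/J_i\times A_R/J_{i'}$. This form must be $\mfg$-invariant, annihilated by $t$ in each argument, and alternating if $i=i'$. With $u=\omega(w_i,v_{i'})$ and $u'=\omega(v_i,w_{i'})$, the first two conditions read
\[
 \omega(w_i,w_{i'})=0,\qquad u\,\xi_i(t)=u'\xi_{i'}(t)=0,\qquad u\,\xi_i+u'\xi_{i'}=0 .
\]
For $i\ne i'$, the space of such forms has dimension two if $[\xi_i]=[\xi_{i'}]$ and $\xi_i(t)=0$, and dimension one otherwise. For $i=i'$, it has dimension one if $\xi_i(t)=0$, and it is zero otherwise. Partition $\PP(P^*)^e$ according to which coordinates coincide and which vanish at $t$. Each part has class in $\Z[\LL]$, and over it the extensions form a product of projective bundles. So this case contributes a polynomial in $\LL$.

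\emph{Case $j_1=j=3$.} The left ideals containing $\mfm^2$ form a Grassmannian. For the others, the quotient has a basis $v_0,v_1,v_2$, where $v_0$ is the image of $1$, such that
\[
 xv_0=\eta(x)v_1+\eta'(x)v_2,\qquad xv_1=\xi(x)v_2,\qquad xv_2=0\qquad(x\in P)
\]
with $\xi,\eta\ne0$. These formulae define a module over $A_R/IA_R$ if and only if $\xi\otimes\eta$ annihilates all $t\otimes x-x\otimes t$ and the image of $I$ in $\mfm^2/\mfm^3$. The left ideal determines $([\xi],[\eta])$. The left ideals with a given pair are parametrized by $\eta'\in P^*/k\eta\cong\Aff^5$.

The image of $I$ lies in $tV\oplus\wedge^2V$. If $[\xi]=[\eta]$, the condition is therefore $\xi(t)\xi(v)=0$ for all $v$ in a subspace of $V$. This defines a union of two linear subspaces of $\PP(P^*)$. If $[\xi]\ne[\eta]$, then $\xi(t)\eta=\eta(t)\xi$ forces $\xi(t)=\eta(t)=0$, and the remaining condition is $\xi\wedge\eta\in K_I$. Such a pair consists of a plane $\Pi\in C_{K_I}$ and two distinct points of $\PP(\Pi)$. Hence $[\Quot_3]-\LL^5(\LL^2+\LL)[C]$ is elementary. By \eqref{eq:frob}, so is $[\Quot_3]^e-2[C]^e$.
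\end{proof}

\subsection{Proof of Theorem~\ref{thm:ideals}}

Let $B$ be the locus $\kappa=6$ in $\X^{\nl}_{10}(5)$. For $I\in B$ we have
\[
 5+\dim K_I=\dim\mfg/(\overline I+\gamma_3)\le10,
\]
with equality if and only if $I\supseteq t\mfg_R+\gamma_3$. So each five-dimensional $K$ arises from exactly one $I$, and the family $(K_I)_{I\in B}$ is full.

We bound $\dim B$. An ideal $I'$ of colength $i$ with $\kappa(I')=6$ is generated by $\binom{i+1}2$ elements. Indeed, take a $k$-basis $x_1,\dots,x_i$ of the quotient that includes the free generators, and take the relations expressing each $tx_a$ and $[x_a,x_b]$ in this basis. Every ideal of colength $i+1\ge6$ with $\kappa=6$ corresponds to a hyperplane in $I'/(tI'+[I',\mfg_R])$ for some such $I'$. Therefore
\[
 \dim B\le\sum_{i=5}^9\Bigl(\binom{i+1}2-1\Bigr)=140<e .
\]

Suppose that $\mu(\X^{\nl}_n(d))=0$ for all $d$ and all $n\le10+36e$. Since $10+36e<e(e-1)$, Propositions~\ref{prop:moment} and~\ref{prop:psi-ideals} allow us to apply Lemma~\ref{lem:isolate} with $B_i=\X^{\nl}_i(5)$, $r=10$, and $s=6$. It gives $\bar\mu(\int_B\beta^2)=0$, which contradicts Corollary~\ref{cor:nonzero}. \qed

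\section{Counting subalgebras}\label{sec:subalgebras}

In this section $*={\le}$. We prove the counterpart of Theorem~\ref{thm:ideals}.

\begin{theorem}\label{thm:subalgebras}
Let $e$ be a prime that is sufficiently large in terms of $c$. Let $\varphi$ be an eigenform of weight $2e+2$, and $\mu$ a $\varphi$-functional. Then $\mu(\X^{\le}_n(d))\ne0$ for some $n$ and $d$.
\end{theorem}

Subalgebras have many more extensions than ideals. In Section~\ref{subsec:type} we show that the unrefined counts determine the counts by type, which lets us discard most extensions. Those that are visible modulo $t$ are treated in Section~\ref{subsec:shallow}. The remaining ones of sizes two and three are treated in Sections~\ref{subsec:two} and~\ref{subsec:three}.

\subsection{Linear forms on \texorpdfstring{$A$}{A}}

The algebra $\mfg$ acts on the right on $A^*$ by $(\lambda x)(a)=\lambda(xa)$. The \emph{degree} of a nonzero $\lambda\in A^*$ is the largest $\delta\le c-1$ such that $\lambda$ does not vanish on $V^{\otimes\delta}$. For a subspace of $A^*$, we write $\gr_\delta$ for the graded pieces of the filtration by degree. Let $\epsilon\in A^*$ be the augmentation, which has degree zero.

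Elements of $\gamma_i$ lower the degree by at least $i$. In particular, $\lambda x\in k\lambda$ implies $\lambda x=0$. Moreover, for a subspace $\mfh\subseteq\mfg$,
\begin{equation}\label{eq:drop}
 \text{if }\mfh+\gamma_2=\mfg\text{ and }\deg\lambda=\delta\ge1,\text{ then }\lambda\mfh\text{ contains a form of degree }\delta-1 .
\end{equation}
For $\bfa\in\N_0^{c-1}$, define numbers $\iota_j(\bfa)$ by
\[
 \sum_{j\ge0}\iota_j(\bfa)X^j=\frac1{1-X}\prod_{i=1}^{c-1}(1-X^i)^{-a_i},
\]
and put $\iota(\bfa)=\iota_{c-1}(\bfa)$.

\begin{lemma}\label{lem:pbw}
Let $\mfk\subseteq\mfg$ be a subalgebra, and let $a_i=\dim\gr_i\mfg-\dim\gr_i\mfk$ for $i\in[c-1]$.
\begin{enumerate}
\item We have $\dim A/\mfk A=\iota(\bfa)$.
\item Let $\lambda\in A^*$ have degree $\delta$ and satisfy $\lambda\mfk=0$. Let $\psi\in\mfk^*$ vanish on $[\mfk,\mfk]$ and on $\mfk\cap\gamma_{c-\delta}$. Then there is $\nu\in A^*$ with $\nu x=\psi(x)\lambda$ for all $x\in\mfk$.
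\end{enumerate}
\end{lemma}

\begin{proof}
Choose a basis of $\mfg$ that contains bases of $\mfk$ and of all $\gamma_i$. Give its elements in $\gamma_i\setminus\gamma_{i+1}$ the order $i$. The enveloping algebra $\mathcal U(\mfg)$ has a basis of ordered monomials $uv$, where $u$ involves the basis elements in $\mfk$ and $v$ the others. The lowest homogeneous parts of these monomials are again linearly independent, by the Poincar\'e--Birkhoff--Witt theorem. So $A$ is the quotient of $\mathcal U(\mfg)$ by the span of the monomials of total order at least $c$. The monomials $v$ of order less than $c$ thus form a basis of $A/\mfk A$, which proves (1).

For (2), extend $\psi$ to the linear form on $\mathcal U(\mfk)$ that vanishes on $1$ and on the square of the augmentation ideal. Put $\nu(uv)=\psi(u)\lambda(v)$. For $x\in\mfk$ we have $\nu(xuv)=\psi(xu)\lambda(v)=\psi(x)\lambda(uv)$. If $\nu(uv)\ne0$, then $u$ has order less than $c-\delta$ and $v$ has order at most $\delta$. Hence $\nu$ factors through $A$.
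\end{proof}

Let $\bfu_1,\dots,\bfu_{c-1}$ be the standard basis of $\Z^{c-1}$, and put $\bfu_c=0$ and $z_c=1$. In an extension of $H$, each $J_i$ is an $H$-submodule of $A_R$. If $j=j_1$, then the $J_i$ are subject to no further condition beyond having a common profile. The multidegrees $\bfe_i$ contribute $\sum_\delta\dim(\gr_\delta\overline J_0^{\perp})\,\bfu_{\delta+1}$ to $\bfb$.

\subsection{Refinement by type}\label{subsec:type}

\begin{prop}\label{prop:type}
Let $\mu$ be a $\varphi$-functional, for any eigenform $\varphi$. If $\mu(\X^{\le}_n(d))=0$ for all $n$ and $d$, then $\mu(\X^{\le}_{r,\bfa}(d))=0$ for all $r$, $\bfa$, and $d$.
\end{prop}

\begin{proof}
In this proof the prime $e$ varies and is unrelated to $\varphi$. An element of $\overline\Z[\LL^{\pm1}]$ that lies in $\mathfrak a_e$ for all large primes $e$ is zero. It therefore suffices to prove each vanishing statement for $\bar\mu$, with $e$ large in terms of $r$ and $d$.

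An extension of size one of $H$ is an $e$-tuple of points of $\PP((\overline HA)^\perp)$ of a common degree $\delta$, and it has $\bfb=\bfu_{\delta+1}$. By \eqref{eq:frob},
\begin{equation}\label{eq:size-one}
 [Y_{1,\bfu_{\delta+1}}]=\dim\gr_\delta(\overline HA)^\perp,\qquad\text{and in particular}\qquad[Y_{1,\bfu_1}]=1 .
\end{equation}

\emph{Step 1: $\mu$ annihilates each level set of $\iota(\bfa(H))$ in $\X^{\le}_r(d)$.} Set all $z_i=1$, and let $s=\dim A$. By \eqref{eq:size-one} and Lemma~\ref{lem:pbw}(1), we have $\Psi=1+\iota U+O(U^2)$, where $\iota$ takes values in $[s]$. For $i_0\in[s]$,
\[
 \prod_{i\in[s]\setminus\{i_0\}}(\Psi-1-iU)=U^{s-1}\prod_{i\ne i_0}(\iota-i)+O(U^s).
\]
The last product is a unit of $\F_e$ times the indicator function of $\{\iota=i_0\}$. Substitute $U=T^e$, integrate over $\X^{\le}_{r'}(d)$, multiply by $T^{r'}$, and sum over $r'$. As $r<e$, the coefficient of $T^{r+(s-1)e}$ is a unit times the class of $\X^{\le}_r(d)\cap\{\iota=i_0\}$. By Proposition~\ref{prop:moment}, it is annihilated by $\bar\mu$.

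\emph{Step 2.} Consider $\iota(\bfa+x\bfb)$ as a polynomial in $x$. For $\bfb=\bfu_i$ with $2\le i\le c$, its degree is less than $c-1$. For $\bfb=\bfu_1$ it equals
\[
 \sum_{j=0}^{c-1}\iota_{c-1-j}(\bfa)\binom{x+j-1}{j}.
\]
This polynomial has degree $c-1$. It determines $\iota_0(\bfa),\dots,\iota_{c-1}(\bfa)$, and hence $\bfa$. Only finitely many types occur in rank $d$. So if $\bfa$ and $\bfa'$ are such types and $e$ is large, then $\iota(\bfa'+e\bfu_i)=\iota(\bfa+e\bfu_1)$ with $i\in[c]$ forces $i=1$ and $\bfa'=\bfa$.

Now take the coefficient of $T^{r+e}$ in Proposition~\ref{prop:moment} with $m=1$. Only extensions of size zero or one occur in it. Sum over the types at which $\iota$ takes the value $\iota(\bfa+e\bfu_1)$. By \eqref{eq:size-one}, the right-hand side becomes $[\X^{\le}_{r,\bfa}(d)]$. The left-hand side is a level set of $\iota$ in $\X^{\le}_{r+e}(d+e)$, which $\mu$ annihilates by Step~1.
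\end{proof}

\subsection{Shallow extensions}\label{subsec:shallow}

We call an extension $N$ \emph{shallow} if $N\supseteq t\mfn_R$, and \emph{deep} otherwise. This property depends only on the profile.

\begin{lemma}\label{lem:shallow}
The class of the variety of shallow extensions of $H$ with a given profile is a polynomial in $\LL$ that depends on $H$ only through its type.
\end{lemma}

\begin{proof}
Shallow extensions correspond to multigraded subalgebras $\mfk=\overline H\oplus\overline N$ of $\mfF$. We construct the images $\mfk_i$ of $\mfk$ in $\mfF/\gamma_{i+1}(\mfF)$ successively for $i\in[c]$. Given $\mfk_{i-1}$, let $\mfp$ be its preimage in $\mfF/\gamma_{i+1}(\mfF)$, and let $\mfz=\gr_i\mfF$, a central ideal. The subalgebras that map onto $\mfk_{i-1}$ are the subspaces $\mfk_i$ with $[\mfp,\mfp]\subseteq\mfk_i$ and $\mfk_i+\mfz=\mfp$.

The component of multidegree zero is prescribed by $H$. The other components can be chosen independently, each in an affine bundle over a Grassmannian. The class of this bundle depends only on the profile and on the dimensions of $\mfp$, $[\mfp,\mfp]$, and $[\mfp,\mfp]\cap\mfz$ in the given multidegree. We must show that these dimensions are determined by the profile and the type.

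By the Shirshov--Witt theorem \cite[Ch.~2]{Reu}, the subalgebra of the free Lie algebra on $V\oplus E$ generated by $\gr_1\mfk_{i-1},\dots,\gr_{i-1}\mfk_{i-1}$ is free on a minimal homogeneous generating set. The degrees and multidegrees of these generators are determined by the multigraded dimensions of those $i-1$ spaces, and hence by the profile and the type. Lift the generators to multihomogeneous elements of $\mfp$. The Hall monomials of degree at most $i$ in these lifts have linearly independent lowest terms, and those of larger degree vanish. Together with $\mfz$, the monomials span $\mfp$. So those of length at least two and degree at most $i$ form a basis of $[\mfp,\mfp]$, and those of degree exactly $i$ form a basis of $[\mfp,\mfp]\cap\mfz$. The dimensions are therefore determined.
\end{proof}

\subsection{Deep extensions of size two}\label{subsec:two}

Let $\mcL(H)$ be the space of all $\lambda_0\in A^*$ for which there is $\lambda_1\in A^*$ with
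\[
 \lambda_0h_0=0\quad\text{and}\quad\lambda_0h_1+\lambda_1h_0=0\qquad\text{for all }h\in H .
\]
It contains $\epsilon$.

\begin{lemma}\label{lem:two}
The map $J\mapsto\overline J^{\perp}$ sends the variety of $H$-submodules $J\subseteq A_R$ with $A_R/J\cong R/t^2$ onto $\PP(\mcL(H))$, and its fibres are affine spaces. Consequently, the deep extensions of size two contribute $U^2\sum_\delta\dim(\gr_\delta\mcL(H))\,z_{\delta+1}$ to $\Psi$.
\end{lemma}

\begin{proof}
A submodule $J$ with quotient $R/t^2$ is the kernel of some $\lambda_0+t\lambda_1\in A^*\otimes R/t^2$ with $\lambda_0\ne0$. We have $\overline J^\perp=k\lambda_0$, and for fixed $\lambda_0$ the form $\lambda_1$ is unique modulo $\lambda_0$. The submodule is $H$-stable if and only if
\[
 \lambda_0h_0=0\quad\text{and}\quad\lambda_0h_1+\lambda_1h_0=\psi(h)\lambda_0\qquad(h\in H)
\]
for some scalars $\psi(h)\in k$. For fixed $\lambda_0$, these conditions are affine-linear in $\lambda_1$, and they are solvable if $\lambda_0\in\mcL(H)$.

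Conversely, suppose that they hold, and let $\delta=\deg\lambda_0$. Each $h$ acts on $A_R/J$ as the scalar $t\psi(h)$, so $\psi$ is $k$-linear and vanishes on $[H,H]$. If $h_0\in\gamma_{c-\delta}$, then $\lambda_0h_1+\lambda_1h_0$ is zero or has degree less than $\delta$, so $\psi(h)=0$. Thus $\psi$ descends to $\overline H$ and satisfies the hypotheses of Lemma~\ref{lem:pbw}(2). Replacing $\lambda_1$ by $\lambda_1-\nu$ shows that $\lambda_0\in\mcL(H)$.

A deep extension of size two has $j_1=2$, since otherwise all its components have colength at most one. It is therefore an $e$-tuple of submodules as above with a common degree $\delta$, and \eqref{eq:frob} gives the last assertion.
\end{proof}

\subsection{Deep extensions of size three}\label{subsec:three}

From now on we let $\dim V=5$ and $e>\dim A$, and we consider only subalgebras $H$ of type
\[
 \bfa=(5,10,0,\dots,0).
\]
We specialize the variables to
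\begin{equation}\label{eq:special}
 z_1=0,\qquad z_2=z,\qquad z_i=1\quad(i\ge3),
\end{equation}
and write $\Phi(U)$ for the resulting specialization of $\Psi$. By Lemmas~\ref{lem:shallow} and~\ref{lem:two},
\begin{equation}\label{eq:Phi}
 \Phi=\Theta+\kappa U^2+\beta U^3+O(U^4),\qquad
 \kappa(H)=z\dim\gr_1\mcL(H)+\sum_{\delta\ge2}\dim\gr_\delta\mcL(H).
\end{equation}
Here $\Theta\in\Lambda[z,U]$ collects the shallow extensions of size at most three and is independent of $H$, while $\beta$ collects the deep extensions of size three. We have $\kappa(H)=0$ in $\F_e[z]$ if and only if $\mcL(H)=k\epsilon$.

Put $H^+=H+(\gamma_c)_R$. Since $\gamma_c$ is central in $\mfF$, the subalgebras $H$ and $H^+$ have the same extensions and the same space $\mcL$. By our choice of type, $\overline{H^+}=\gamma_3$. Define
\[
 \mfh=\{h_1\mid h\in H^+,\ h_0=0\}\supseteq\gamma_3,
 \qquad
 \vartheta\colon\gamma_3\to\mfg/\mfh,\quad h_0\mapsto h_1+\mfh\quad(h\in H^+).
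\]
The linear map $\vartheta$ vanishes on $\gamma_c$. It also vanishes on $[\gamma_3,\gamma_3]$, because $[\gamma_3,\mfg]\subseteq\mfh$. Apply Lemma~\ref{lem:pbw}(2) with $\mfk=\gamma_3$ and $\lambda=\epsilon$. For each linear form $\sigma$ on $\mfg$ that vanishes on $\mfh$, we obtain $\nu_\sigma\in A^*$ with
\begin{equation}\label{eq:nu}
 \nu_\sigma h_0=\sigma(h_1)\,\epsilon\qquad\text{for all }h\in H^+ .
\end{equation}

\begin{lemma}\label{lem:kappa}
We have $\kappa(H)=0$ if and only if $\mfh+\gamma_2=\mfg$.
\end{lemma}

\begin{proof}
Every $\lambda_0\in\mcL(H)$ satisfies $\lambda_0\mfh=0$. If $\mfh+\gamma_2=\mfg$, then $\lambda_0\in k\epsilon$ by \eqref{eq:drop}. Otherwise there is a nonzero linear form $\sigma$ on $\mfg$ that vanishes on $\mfh+\gamma_2$. Let $\lambda_0\in A^*$ agree with $\sigma$ on $V$ and vanish in all other degrees. Then $\lambda_0x=\sigma(x)\epsilon$ for all $x\in\mfg$, and $\lambda_1=-\nu_\sigma$ shows that $\lambda_0\in\mcL(H)$.
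\end{proof}

If $\kappa(H)=0$, let $K_H\subseteq\wedge^2V^*$ be the annihilator of $(\mfh\cap\gamma_2)/\gamma_3$, so that $\mfg/\mfh\cong K_H^*$. Let $C$ be the family of the sections $C_{K_H}$.

\begin{prop}\label{prop:three}
On the locus $\kappa=0$ we have $\beta=z\,(5+2[C]^e)+\beta_0$, where $\beta_0$ does not involve $z$.
\end{prop}

\begin{proof}
Let $N$ be a deep extension of size three. If $\epsilon\in\overline J_i^\perp$ for some $i$, then $b_1>0$ and $N$ is removed by \eqref{eq:special}. We first show that this happens unless $A_R/J_i\cong R/t^2\oplus k$.

If $A_R/J_i$ is $R/t^2$ or $R/t^3$, then Lemma~\ref{lem:two} applies to $J_i+t^2A_R$ and gives $\overline J_i^\perp\subseteq\mcL(H)=k\epsilon$. This covers the case $j_1=2$, and the cyclic quotients with $j_1=3$.

Suppose that $j_1=1$, and write $\overline J_i^\perp=k\lambda^{(i)}$. There is one orbit of multidegrees $\alpha$ with $|\alpha|\ge2$ for which $(\mfF_\alpha)_R/N_\alpha\cong R/t^2$, and all other components with $|\alpha|\ge2$ have colength zero. Write $N_\alpha$ as the kernel of $\omega_0+t\omega_1$, where $0\ne\omega_0\in\mfF_\alpha^*$. Since $tAy_i\subseteq N$, the form $\omega_0$ vanishes on $[Ay_i,\overline N_{\alpha-\bfe_i}]$ for all $i$. For $|\alpha|\ge3$ these spaces span $\mfF_\alpha$, which is impossible. So $\alpha=\bfe_i+\bfe_{i'}$ and, after scaling,
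\[
 \omega_0([ay_i,a'y_{i'}])=\lambda^{(i)}(a)\,\lambda^{(i')}(a')\qquad(a,a'\in A).
\]
For $x\in\mfh$, some element $tx+O(t^2)$ of $H^+$ acts as a scalar on $(\mfF_\alpha)_R/N_\alpha$. Hence $\omega_0\circ\operatorname{ad}x$ is a multiple of $\omega_0$, and so it is zero by nilpotency. This means that $\lambda^{(i)}x\otimes\lambda^{(i')}+\lambda^{(i)}\otimes\lambda^{(i')}x=0$. Therefore $\lambda^{(i)}x\in k\lambda^{(i)}$, and $\lambda^{(i)}x=0$. By \eqref{eq:drop}, $\lambda^{(i)}\in k\epsilon$.

We are left with $e$-tuples of $H$-submodules $J$ such that $A_R/J\cong R/t^2\oplus k$. The annihilator of a submodule with this quotient in $A^*\otimes R/t^2$ has the form $k(\lambda_0+t\lambda_1)\oplus tM$. Here $M=\overline J^\perp$ has dimension two, $0\ne\lambda_0\in M$, and for fixed $\lambda_0$ the form $\lambda_1$ is unique modulo $M$. The submodule is $H$-stable if and only if
\begin{equation}\label{eq:stable}
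 Mh_0\subseteq M,\qquad\lambda_0h_0=0,\qquad\lambda_0h_1+\lambda_1h_0\in M\qquad\text{for all }h\in H^+ .
\end{equation}
In particular, $\lambda_0\mfh\subseteq M$. Let $\delta=\deg\lambda_0$. If $\delta\ge1$, then \eqref{eq:drop} shows that $\lambda_0\mfh$ is a line of degree $\delta-1$ and that $M=k\lambda_0\oplus\lambda_0\mfh$. So $\epsilon\in M$ if $\delta\le1$. Writing $\Sigma_\delta$ for the family of the submodules with a given $\delta$, we obtain
\[
 \beta=\sum_{\delta\ge2}[\Sigma_\delta]^e\,z_\delta z_{\delta+1}=z\,[\Sigma_2]^e+\sum_{\delta\ge3}[\Sigma_\delta]^e .
\]

It remains to determine $[\Sigma_2]$ modulo $\LL-1$. Let $\lambda_0$ be any form of degree two with $\dim\lambda_0\mfh=1$, and put $M=k\lambda_0\oplus\lambda_0\mfh$. The first two conditions in \eqref{eq:stable} hold, because $h_0\in\gamma_3$. As $\lambda_0\gamma_2\subseteq k\epsilon$, we have $\lambda_0x\equiv\sigma(x)\epsilon$ modulo $M$ for a linear form $\sigma$ on $\mfg$ that vanishes on $\mfh$. By \eqref{eq:nu}, the form $\lambda_1=-\nu_\sigma$ satisfies the third condition, which is affine-linear. Hence $\Sigma_2$ maps onto the set of all such $[\lambda_0]$, and the fibres are affine spaces.

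Let $\lambda_{[i]}$ be the restriction of $\lambda_0$ to $V^{\otimes i}$, and let $x_{[i]}$ be the component of degree $i$ of $x\in\mfg$. Then
\[
 \lambda_0x=\lambda_{[2]}(x_{[1]}\otimes{\cdot}\,)+\bigl(\lambda_{[1]}(x_{[1]})+\lambda_{[2]}(x_{[2]})\bigr)\epsilon .
\]
Since $\mfh$ maps onto $V$, we have $\dim\lambda_0\mfh=1$ if and only if $\lambda_{[2]}=\xi\otimes\eta$ with $\xi,\eta\in V^*$, and the coefficient of $\epsilon$ is a multiple of $\xi(x_{[1]})$ as a function on $\mfh$. Restricted to $\mfh\cap\gamma_2$, the second condition says that $\xi\wedge\eta\in K_H$. If this holds, then $\lambda_{[1]}$ is determined modulo $\xi$, and $\lambda_{[0]}$ is arbitrary. So the set of the $[\lambda_0]$ maps, with fibres $\Aff^2$, onto
\[
 \{([\xi],[\eta])\in\PP(V^*)^2\mid\xi\wedge\eta\in K_H\}.
\]
This set has class $[\PP^4]+(\LL^2+\LL)[C]$. Thus $[\Sigma_2]\equiv5+2[C]$ modulo $\LL-1$, and $[\Sigma_2]^e=5+2[C]^e$.
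\end{proof}

\subsection{Proof of Theorem~\ref{thm:subalgebras}}

Let $B\subseteq\X^{\le}_{20,\bfa}(5)$ be the locus where $\mfh+\gamma_2=\mfg$. It does not depend on $e$, and by Lemma~\ref{lem:kappa} it is the locus $\kappa=0$.

We check that the family $(K_H)_{H\in B}$ is full. The module $H^++t^2\mfg_R$ has colength $15+\dim K_H$. Hence $\dim K_H\le5$, with equality if and only if $H=H^++t^2\mfg_R$, that is,
\[
 H=\{h\in\mfg_R\mid h_0\in\gamma_3,\ h_1+\mfh=\vartheta(h_0)\}.
\]
Conversely, fix $K$ of dimension five. The subspaces $\mfh\supseteq\gamma_3$ with $\mfh+\gamma_2=\mfg$ that give rise to $K$ are parametrized by $\Hom(V,K^*)$. For each of them and each $\vartheta\in\Hom\bigl(\gamma_3/([\gamma_3,\gamma_3]+\gamma_c),K^*\bigr)$, the displayed module is a subalgebra, and it lies in $B$. So the fibre over $K$ is an affine space whose dimension is independent of $K$.

Let $e$ be a prime larger than $c$, $\dim\mfg$, $\dim B$, and $6(\dim A)^2+1$. Suppose that $\mu(\X^{\le}_n(d))=0$ for all $n$ and $d$. By Proposition~\ref{prop:type}, the map $\bar\mu$ annihilates both sides of the formula in Proposition~\ref{prop:moment}, which we take with $d=5$. The entries of all types in rank five are less than $e$. The monomials in $\bfz$ whose exponent is congruent to $\bfa$ modulo $e$ therefore come exactly from the subalgebras of type $\bfa$. We keep these monomials, divide by $\bfz^{\bfa}$, replace $z_i^e$ by $z_i$, and specialize as in \eqref{eq:special}. It follows that $\bar\mu$ annihilates
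\[
 \sum_iT^i\int_{\X^{\le}_{i,\bfa}(5)}\Phi(T^e)^m\quad\bmod T^{e(e-1)}\qquad\text{for all }m\ge0 .
\]

The function $\kappa$ in \eqref{eq:Phi} takes values in a set of $s=(\dim A)^2$ elements, and $20+6se<e(e-1)$. Lemma~\ref{lem:isolate} with $r=20$ gives $\bar\mu(\int_B\beta^2)=0$. By Proposition~\ref{prop:three}, the coefficient of $z^2$ in this identity reads
\[
 \bar\mu\Bigl(\int_B(5+2[C]^e)^2\Bigr)=0 .
\]
This contradicts Corollary~\ref{cor:nonzero}. \qed

\section{Proofs of Theorems~\ref{thm:A}, \ref{thm:B}, and~\ref{thm:C}}\label{sec:proofs}

We apply Theorems~\ref{thm:ideals} and~\ref{thm:subalgebras} to two kinds of functionals. Multiplicities give Theorem~\ref{thm:B}. Multiplicities twisted by Galois elements give the statements on densities.

\subsection{Multiplicities --- proof of Theorem~\ref{thm:B}}

For $M\in\mathcal R$, let $m_j(M)$ be the multiplicity of $\rho_\varphi(-j)$ in $M$. Then $\mu(M)=\sum_jm_j(M)\LL^j$ is a $\varphi$-functional. By Theorem~\ref{thm:ideals} or Theorem~\ref{thm:subalgebras}, we have $\mu(\X^*_n(d))\ne0$ for some $n$ and $d$. By Proposition~\ref{prop:large-d}, this holds for the same $n$ and all large $d$. \qed

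\subsection{Densities --- proofs of Theorems~\ref{thm:A} and~\ref{thm:C}}

For an eigenform $\varphi$ and $g\in G_\Q$, let $\mu_g$ be the $\varphi$-functional given on the irreducible representations related to $\varphi$ by
\[
 \mu_g(\rho_\varphi(-j)\otimes\tau)=\tr(\tau(g))\,\LL^j .
\]
For each variety $Y$, the map $g\mapsto\mu_g(Y)$ is locally constant.

\begin{lemma}\label{lem:density}
Let $Y_0,\dots,Y_r$ be varieties and $P_0,\dots,P_r\in\Q[X]$. Suppose that the primes $p$ with $|Y_i(\F_p)|=P_i(p)$ for all $i$ have positive upper density. Then there is $g\in G_\Q$ with $\mu_g(Y_i)=0$ for all $i$.
\end{lemma}

\begin{proof}
Let $\mathcal G$ be the image of $G_\Q$ in its action on $\Q_\ell(-1)$ and on all $H^*_c((Y_i)_{\overline\Q},\Q_\ell)$. It is a compact $\ell$-adic Lie group. The equations
\begin{equation}\label{eq:trace}
 \tr\bigl(x\mid\chi(Y_i)\bigr)=P_i\bigl(\tr(x\mid\Q_\ell(-1))\bigr)\qquad(0\le i\le r)
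\end{equation}
define a closed analytic subset of $\mathcal G$ that is stable under conjugation. If its interior were empty, it would have Haar measure zero, and by Chebotarev's theorem our set of primes would have density zero; cf.\ \cite[Chs.~5, 6]{Serre}. So \eqref{eq:trace} holds on a coset $gG'$ of an open normal subgroup $G'$ of $G_\Q$. Shrink $G'$ so that $\tau$ is trivial on $G'$ whenever $\rho_\varphi(-j)\otimes\tau$ occurs in some $\chi(Y_i)$.

For an irreducible representation $M$, the function $x\mapsto\tr(gx\mid M)$ on $G'$ is a matrix coefficient of the semisimple representation $M|_{G'}$. By (G1) and Clifford theory, $M|_{G'}$ contains $\rho_\varphi(-j)|_{G'}$ only if $M$ has the form $\rho_\varphi(-j)\otimes\tau$. In that case the function is $\tr(\tau(g))$ times the nonzero function $x\mapsto\tr(gx\mid\rho_\varphi(-j))$. The spaces of matrix coefficients of non-isomorphic irreducible representations of $G'$ are linearly independent, and the right-hand side of \eqref{eq:trace} involves only representations of dimension one. Hence the coefficient of $\LL^j$ in $\mu_g(Y_i)$ vanishes for every $j$.
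\end{proof}

\begin{theorem}\label{thm:density}
Let $c\ge3$ and $*\in\{\le,\nl\}$. There are $n_0$ and $d_0$ such that, for all $d\ge d_0$ and all $P_0,\dots,P_{n_0}\in\Q[X]$, the primes $p$ with $a^*_{p^n}(F_{c,d})=P_n(p)$ for all $n\le n_0$ have density zero. If $*={\nl}$, one may take $n_0=5374$.
\end{theorem}

\begin{proof}
Choose $e$ as in Theorem~\ref{thm:subalgebras} if $*={\le}$, and $e=149$ if $*={\nl}$. Choose an eigenform $\varphi$ of weight $2e+2$. Let $g\in G_\Q$. By Theorem~\ref{thm:ideals} or Theorem~\ref{thm:subalgebras}, there is $n$ for which the polynomial that Proposition~\ref{prop:large-d} attaches to $\mu_g$ is nonzero. For ideals we may take $n\le10+36\cdot149=5374$. This polynomial is determined by the values of $\mu_g$ on finitely many varieties, so it is constant in a neighbourhood of $g$.

As $G_\Q$ is compact, there are $n_0$ and $d_0$ with the following property: for all $g\in G_\Q$ and $d\ge d_0$, we have $\mu_g(\X^*_n(d))\ne0$ for some $n\le n_0$. The theorem follows from \eqref{eq:transfer} and Lemma~\ref{lem:density}.
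\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $d\ge d_0$, and suppose that $\zeta^*_{F_{c,d},p}(s)=W(p,p^{-s})$ for infinitely many primes $p$. Then $W=\sum_{n\ge0}P_n(X)Y^n$ with $P_n\in\Q(X)$, and for each $n$ we have $a^*_{p^n}(F_{c,d})=P_n(p)$ for all but finitely many of these primes. A rational function with integer values at infinitely many integers is a polynomial. So Theorem~\ref{thm:density} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
A group of order $p^n$ has class at most $n$. For $n\le5374$, the number $a^{\nl}_{p^n}(G)$ is therefore the same for the free group of rank $d$ and for all $F_{c,d}$ with $c\ge5374$. It suffices to take the largest of the constants $d_0$ that Theorem~\ref{thm:density} provides for $3\le c\le5374$.
\end{proof}

\end{document}
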